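\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
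\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The inverse Galois problem for linear and unitary groups of fixed rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$ be any integer and $p\geq 5$ a prime. We show that $\SL_n(\FF_p)$ is the Galois group of a regular extension of $\QQ(t)$ if $p\not\equiv -1 \pmod{12}$, and that $\SU_n(\FF_p)$ is if $p\not\equiv 1\pmod{12}$. In particular, for every such $n$ and $p$, at least one of the simple groups $\PSL_n(\FF_p)$ and $\PSU_n(\FF_p)$ is a Galois group over $\QQ$. We need neither a lower bound on $n$ in terms of $p$ nor a condition on $\gcd(n,p\mp 1)$. The extensions come from hypergeometric sheaves on a norm one torus and from the cohomology of their quadratic twists; the inversion map of the torus controls the determinant.
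\end{abstract}

\maketitle

\section{Introduction}

The \defi{Inverse Galois Problem} is the question of which finite groups are Galois groups over $\QQ$; the expected answer is all of them. We call a finite or profinite group \defi{regular over $\QQ$} if it is the Galois group of an extension of $\QQ(t)$ in which $\QQ$ is algebraically closed. This property passes to quotients. By Hilbert's irreducibility theorem, a finite group that has it is a Galois group over every number field. Our general reference is \cite{MM}.

Since the recent realization of $M_{23}$ in \cite{M23}, the simple groups that remain are all of Lie type. For these, a natural first goal is to fix a Dynkin diagram and to realize a simple group of that type over $\FF_p$ for all primes $p$ at once, small primes aside. This has been done for $G_2$, $F_4$ and $E_8$ (see \cite{GLY} and its references), and by Zywina for $A_1$ and for the diagrams $B_n$ and $D_n$ \cite{ZywPSL2,ZywO}. In this paper we do it for all the remaining diagrams of type $A$.

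\subsection{The groups}

Fix an integer $n\geq 3$ and a prime $p\geq 5$. Let $\ZZ_{p^2}$ be the ring of integers of the unramified quadratic extension of $\QQ_p$. Up to isometry there is one unimodular Hermitian form on $\ZZ_{p^2}^n$. Its isometry group is $\Un_n(\ZZ_p)$, and $\SU_n(\ZZ_p)$ is the subgroup of elements of determinant $1$. Reduction modulo $p$ gives the finite groups $\SU_n(\FF_p)\subseteq \Un_n(\FF_p)\subseteq \GL_n(\FF_{p^2})$.

The groups $\SL_n(\FF_p)$ and $\SU_n(\FF_p)$ are perfect. Their quotients $\PSL_n(\FF_p)$ and $\PSU_n(\FF_p)$ by their centers are the two simple groups of type $A_{n-1}$ over $\FF_p$. These have index $\gcd(n,p-1)$ in $\PGL_n(\FF_p)$ and index $\gcd(n,p+1)$ in $\PGU_n(\FF_p)$, respectively. It is not hard to construct Galois representations whose images contain $\SL_n(\FF_p)$ or $\SU_n(\FF_p)$. The difficulty is to keep the image from being larger, that is, to control the determinant.

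\subsection{Main results}

Write $\varphi$ for Euler's function.

\begin{theorem}\label{T:main}
Let $n\geq 3$ be an integer, and let $K$ be an imaginary quadratic field whose discriminant $-d$ satisfies
\[
\varphi(d)<2n \ \text{ if $n$ is odd},\qquad \varphi(d)<4\lfloor n/4\rfloor \ \text{ if $n$ is even}.
\]
Take any prime $p\geq 5$.
\begin{enumerate}[\upshape(i)]
\item If $p$ splits in $K$, then $\SL_n(\ZZ_p)$, $\SL_n(\FF_p)$ and $\PSL_n(\FF_p)$ are regular over $\QQ$.
\item If $p$ is inert in $K$, then $\SU_n(\ZZ_p)$, $\SU_n(\FF_p)$ and $\PSU_n(\FF_p)$ are regular over $\QQ$.
\end{enumerate}
\end{theorem}

The values $d=3$ and $d=4$ are allowed for every $n$, which gives the following.

\begin{corollary}\label{C:main}
Take any integer $n\geq 3$ and any prime $p\geq 5$.
\begin{enumerate}[\upshape(i)]
\item If $p\not\equiv -1\pmod{12}$, then $\SL_n(\FF_p)$ and $\PSL_n(\FF_p)$ are regular over $\QQ$.
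\item If $p\not\equiv 1\pmod{12}$, then $\SU_n(\FF_p)$ and $\PSU_n(\FF_p)$ are regular over $\QQ$.
\item \label{C:main iii} At least one of the simple groups $\PSL_n(\FF_p)$ and $\PSU_n(\FF_p)$ is regular over $\QQ$.
\end{enumerate}
\end{corollary}

Other fields give more primes. For instance, one may take $d=8$ when $n=3$, and $d=7$, $8$, $15$, $20$ or $24$ when $n=5$. For an odd prime $\ell<n/2$ the field $\QQ(\sqrt{-\ell})$ is allowed. If $\ell$ is a non-square modulo $p$, then $p$ splits in one of $\QQ(\sqrt{-1})$ and $\QQ(\sqrt{-\ell})$ and is inert in the other. Hence:

\begin{corollary}
If $p\geq 5$ and some odd prime $\ell<n/2$ is a non-square modulo $p$, then $\SL_n(\FF_p)$ and $\SU_n(\FF_p)$ are both regular over $\QQ$.
\end{corollary}

We do not obtain both groups for all $p$. For a fixed $n$, the primes that are inert in all the allowed fields have positive density, and so do those that split in all of them.

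\subsection{Earlier work and neighboring cases}

The rigidity method realizes many of the groups $\PGL_n(\FF_p)$ and $\PGU_n(\FF_p)$. It reaches the simple groups of general rank under congruence conditions on $p$ together with the restriction $\gcd(n,p\mp1)\leq 2$; see \cite[III.10]{MM}. More is known for small $n$. Thompson \cite{Tho} realized $\PSL_3(\FF_p)$ for $p\equiv 1 \pmod 4$, and Malle \cite{Mal} realized $\PSU_3(\FF_p)$ for $p\equiv 3\pmod 4$. Through orthogonal groups in dimension $6$, Zywina \cite{ZywO} realized each of $\PSL_4(\FF_p)$ and $\PSU_4(\FF_p)$ for all $p\geq5$ outside six residue classes modulo $840$. Thus Corollary~\ref{C:main}(\ref{C:main iii}) was known for $n=3$ and $n=4$, and for $n=4$ our theorem adds only the groups $\SL_4$ and $\SU_4$.

For the groups $\SL_n$ themselves, the best general result that we know is that of Dettweiler and Reiter \cite{DR3}, which extends \cite{Det}. They prove that $\SL_n(\FF_q)$ and its $p$-adic analogue are regular over $\QQ$ when $q>3$ is odd and $n>8\varphi(q-1)+11$. This allows non-prime fields, but for a given $n$ it covers only finitely many $q$. A recent preprint of Nesterov \cite{Nes} uses cyclic covers of the line, and states realizations of the simple groups $\PSL_n(q)$ and $\PSU_n(q)$ for certain even $n$ under congruence conditions on both $n$ and $q$. One example is $\PSL_n(\FF_p)$ with $p\equiv 1\pmod 3$ and $n$ even and prime to $3$. As far as we know, Corollary~\ref{C:main}(\ref{C:main iii}) is new for every $n\geq 5$. So are, for example, the cases $\PSL_5(\FF_p)$ with $p\equiv 1\pmod{20}$ and $\PSU_5(\FF_p)$ with $p\equiv -1\pmod{20}$, for all but finitely many $p$.

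The case $n=2$ is of a different nature. The group $\PSL_2(\FF_p)$ is always a Galois group over $\QQ$ \cite{ZywPSL2}, but $\SL_2(\FF_p)$ has been realized only for a few primes; see \cite{Kar}.

\subsection{A special case}

We illustrate the method with $n=3$ and $p\equiv 1\pmod 3$. Nothing here is needed later.

Let $\omega\in\ZZ_p$ be a primitive cube root of unity. Let $A$ and $B$ be the companion matrices of $(x-1)^2(x-\omega)$ and $(x+1)^2(x+\omega)$. Then $A^{-1}B$ is a reflection, and the four matrices
\[
A,\quad A^{-1}B,\quad -B^{-1},\quad -I
\]
have product $I$. They are the monodromy matrices at $0$, $1$, $\infty$ and $-1$ of a rigid local system $\calH$ on $\GG_m-\{\pm1\}$, and modulo $p$ they generate a group containing $\SL_3(\FF_p)$. The conjugacy class of $A$ is not rational, so $\calH$ does not descend to $\GG_m$ over $\QQ$. However, $-B^{-1}$ is conjugate to $A^{-1}$. So $\calH$ does descend to the norm one torus $T$ of $\QQ(\sqrt{-3})$, on which the Galois action exchanges $0$ and $\infty$.

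It remains to understand the character $\varepsilon=\det \calH$ of the arithmetic fundamental group. The inversion map of $T$ is defined over $\QQ$, and it carries $\calH$ to its dual up to a quadratic twist. It therefore sends $\varepsilon^2$ to $\varepsilon^{-2}$. Now pull back by $z\mapsto z^{12}$. This makes $\varepsilon^2$ a character of $\Gal(\Qbar/\QQ)$, and such a character is fixed by inversion. So $\varepsilon^4=1$ on the cover, and there $\calH\otimes\varepsilon$ has trivial determinant. The cover is again a rational curve, and we obtain the group $\SL_3(\FF_p)$.

In even rank this argument breaks down. The reflection becomes a transvection, the duality acquires a Tate twist, and the determinant contains a power of the cyclotomic character that need not be an $n$-th power. We then use a hypergeometric sheaf of about half the rank, and take $H^1$ of a two-parameter family of its quadratic twists. This removes the Tate twist. One parameter runs over $T$, and inversion in that parameter shows that the determinant is quadratic on suitable lines. A rational double cover of such a line makes the determinant trivial.

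\subsection{Overview}

In \S\ref{S:hyper} we descend hypergeometric sheaves to the norm one torus and determine their dualities. The matrices are those of Levelt and Beukers--Heckman \cite{BH}. Putting non-rational classes at conjugate branch points is a standard device of the rigidity method \cite[Chapter I]{MM}.

In \S\ref{S:twists} we construct the families of quadratic twists needed for even $n$. Their monodromy is computed with Katz's middle convolution \cite{Katz}, in the matrix form due to Dettweiler and Reiter \cite{DR1,DR2}. Passing to even weight through quadratic twists, and removing a last quadratic character on a rational cover, is a technique used for orthogonal groups in \cite{ZywO}. Sheaves of even weight are also the source of the groups $\SL_n$ in \cite{DR3}, where the determinant is found by a different method.

In \S\ref{S:criterion} we give a criterion for a sheaf on the line to produce a regular realization. As in Hall's work \cite{Hall}, it combines a reflection with a suitable unipotent element and the classification of finite reflection groups. We verify the criterion for odd $n$ in \S\ref{S:odd} and for even $n$ in \S\ref{S:even}.

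\subsection*{Notation}

Fix an imaginary quadratic field $K\subseteq\Qbar\subseteq\CC$ of discriminant $-d$, a prime $p\geq 5$ with $p\nmid d$, and a prime $\lambda$ of $K$ above $p$. Put $E=K_\lambda$, let $\OO$ be its ring of integers, and let $k$ be an algebraic closure of $\OO/\lambda$. We set $G=\SL_n$ if $p$ splits and $G=\SU_n$ if $p$ is inert. In the inert case, $c$ is the non-trivial automorphism of $E/\QQ_p$; it induces complex conjugation on $K$. \emph{In the split case, every assertion involving $c$ is to be ignored.} We write $\Gal_\QQ=\Gal(\Qbar/\QQ)$, and $\chi$ for the cyclotomic character.

A \defi{sheaf} is a lisse $E$-sheaf, that is, a continuous representation of the \'etale fundamental group over $E$. For a sheaf $\calV$, we write $\calV^\vee$ for its dual and $\calV^c$ for the sheaf obtained by applying $c$ to the coefficients. We let $\overline{\calV}$ be the semisimplified reduction of $\calV$ modulo $\lambda$, viewed as a representation of the \emph{geometric} fundamental group over $k$. The image of this representation is $\Gamma(\calV)$. For an invertible function $f$, we let $\kappa(f)$ be the quadratic character defined by $\sqrt f$.

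A \defi{reflection} is a matrix conjugate to $\operatorname{diag}(-1,1,\dots,1)$. A \defi{transvection} is a unipotent matrix $g$ with $\rank(g-I)=1$.

\section{Hypergeometric sheaves on a norm one torus}\label{S:hyper}

\subsection{The torus}

Let $T$ be the kernel of the norm map $\operatorname{Res}_{K/\QQ}\GG_m\to\GG_m$. Thus $T(\QQ)$ is the group of elements of norm $1$ in $K$; it contains elements of infinite order. The smooth compactification $\overline T$ is a conic with a rational point, so $\overline T\cong \PP^1_\QQ$. Over $K$ there is a coordinate $z\colon T_K\xrightarrow{\sim}\GG_m$. The points $z=\pm1$ are rational. The points $z=0$ and $z=\infty$ are exchanged by every $\sigma\in\Gal_\QQ$ that is non-trivial on $K$. The function $\Tr z:=z+z^{-1}$, the power maps $[m]\colon z\mapsto z^m$ and the inversion $\iota:=[-1]$ are defined over $\QQ$. Put
\[
U=T-\{1,-1\}.
\]

\begin{lemma}\label{L:torus}
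Let $\varepsilon\colon\pi_1(T)\to E^\times$ be a continuous character with $\iota^*\varepsilon=\varepsilon^{-1}$. Then $[12]^*\varepsilon$ is a character of $\Gal_\QQ$ of order at most $2$.
\end{lemma}

\begin{proof}
The identity of $T$ gives a decomposition $\pi_1(T)=\Delta\rtimes\Gal_\QQ$ with $\Delta\cong\widehat\ZZ$. The map $[m]$ acts as multiplication by $m$ on $\Delta$ and as the identity on $\Gal_\QQ$. The group $\Gal(\Qbar/K)$ acts on $\Delta$ through $\chi$. So the order of its group of coinvariants is the number of roots of unity in $K$, which divides $12$. Hence $[12]^*\varepsilon$ is trivial on $\Delta$. On $\Gal_\QQ$ it agrees with both $\varepsilon$ and $\iota^*\varepsilon=\varepsilon^{-1}$.
\end{proof}

\subsection{The matrices}\label{SS:matrices}

Let $\chi_K$ be the quadratic character of $K$; it is odd and primitive of conductor $d$. Let $H\subseteq(\ZZ/d\ZZ)^\times$ be its kernel, and put $e=|H|=\varphi(d)/2$. With $\zeta=\exp(2\pi i/d)$, define
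\[
\Phi(x)=\prod_{a\in H}(x-\zeta^a)\in \OO_K[x].
\]
Since $-1\notin H$, no root of $\Phi$ is the inverse of a root of $\Phi$. Fix an integer $h\geq 2$, and let $P$ be one of the polynomials
\begin{equation}\label{E:P}
(x-1)^{h-e}\,\Phi(x)\quad(\text{with } h>e)\qquad\text{or}\qquad (x-1)^h.
\end{equation}
Let $P^*$ be the monic polynomial whose roots are the inverses of those of $P$; it is the complex conjugate of $P$. We will use without comment that distinct roots of unity of order dividing $8d$ stay distinct in characteristic $p$.

\begin{lemma}\label{L:coprime}
The polynomials $P(x)$ and $P(-x)$ are coprime modulo $\lambda$.
\end{lemma}

\begin{proof}
Since $d\geq 3$, the number $-1$ is not a root of $P$. Take $a\in H$. If $d$ is odd, then $-\zeta^a$ has order $2d$. Otherwise $4\mid d$ and $-\zeta^a=\zeta^{a(1+d/2)}$. The class of $1+d/2$ generates the kernel of $(\ZZ/d\ZZ)^\times\to(\ZZ/\frac d2\ZZ)^\times$, so $\chi_K(1+d/2)=-1$ by primitivity. In neither case is $-\zeta^a$ a root of $P$.
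\end{proof}

Let $A,B\in\GL_h(\OO)$ be the companion matrices of $P(x)$ and $(-1)^hP(-x)$. Then $-B$ is conjugate to $A$ in $\GL_h(\OO)$. The matrix $A-B$ has rank $1$ over $E$ and over $k$. The matrix
\[
r:=A^{-1}B
\]
has determinant $(-1)^h$. Over both fields, $r$ is therefore a reflection if $h$ is odd and a transvection if $h$ is even.

The group $\langle A,B\rangle$ acts irreducibly on $k^h$. Indeed, given an invariant subspace, $A$ and $B$ agree either on it or on the quotient by it, and they have no common eigenvalue. In particular $\langle A,B\rangle$ is absolutely irreducible over $E$.

Choose standard loops $\gamma_0,\gamma_1,\gamma_\infty,\gamma_{-1}$ generating $\pi_1(U(\CC))$, with product $1$. Define $\rho\colon \pi_1(U_{\Qbar})\to\GL_h(\OO)$ by
\begin{equation}\label{E:rho}
\rho(\gamma_0)=A,\qquad \rho(\gamma_1)=r,\qquad \rho(\gamma_\infty)=-B^{-1},\qquad \rho(\gamma_{-1})=-I.
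\end{equation}
Levelt's theorem \cite[Theorem 3.5]{BH} concerns two invertible matrices with coprime characteristic polynomials whose difference has rank $1$. It says that they are simultaneously conjugate to their companion matrices. So $\rho$ is, up to isomorphism, the only representation of rank $h$ over $E$ with the following property:
\begin{itemize}
\item[$(*)_P$] $\gamma_0$ and $\gamma_\infty$ have characteristic polynomials $P$ and $P^*$, the image of $\gamma_1-1$ is a line, and $\gamma_{-1}$ acts as $-I$.
\end{itemize}
Likewise, $(*)_{P^*}$ determines a unique representation.

\subsection{The sheaf}

\begin{proposition}\label{P:hyper}
There is a sheaf $\calH$ on $U$, over $\QQ$, whose geometric monodromy representation is $\rho$ and which has the following properties.
\begin{enumerate}[\upshape(i)]
\item \label{P:hyper odd} If $h$ is odd, then $\calH^c\cong\calH^\vee$ and $\iota^*\calH\cong\calH^\vee\otimes\nu$ for a character $\nu$ of $\Gal_\QQ$ with $\nu^2=1$.
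\item \label{P:hyper even} If $h$ is even, then $\calH^c\cong\calH^\vee(-1)$ and $\iota^*\calH\cong \calH^\vee(-1)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{P:hyper}}

Let $D$ be a decomposition group at the rational point $z=1$, with inertia subgroup generated by $\gamma_1$. Choose a continuous section $\Gal_\QQ\to D$. Then $\pi_1(U)=\pi_1(U_{\Qbar})\rtimes\Gal_\QQ$.

Take $\sigma\in\Gal_\QQ$. By the branch cycle lemma \cite[I.2]{MM}, the element $\sigma\gamma_s\sigma^{-1}$ is conjugate in $\pi_1(U_{\Qbar})$ to $\gamma_{\sigma(s)}^{\chi(\sigma)}$. If $\sigma$ is trivial on $K$, then it fixes $0$ and $\infty$, and raising to the power $\chi(\sigma)$ permutes the roots of $P$. Otherwise $\sigma$ exchanges $0$ and $\infty$, and raising to the power $\chi(\sigma)$ exchanges the roots of $P$ with those of $P^*$. In both cases the representation $\gamma\mapsto\rho(\sigma\gamma\sigma^{-1})$ satisfies $(*)_P$. So there is a matrix $M_\sigma\in\GL_h(E)$, unique up to a scalar, such that
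\[
M_\sigma\,\rho(\gamma)\,M_\sigma^{-1}=\rho(\sigma\gamma\sigma^{-1})\qquad\text{for all }\gamma\in\pi_1(U_{\Qbar}).
\]
Since $M_\sigma rM_\sigma^{-1}=r^{\chi(\sigma)}$, the matrix $M_\sigma$ preserves the line $L=\im(r-I)$. We normalize it to act trivially on $L$. By uniqueness, $\sigma\mapsto M_\sigma$ is then a homomorphism. It is continuous, because the vectors $\rho(\gamma)v$ with $v\in L$ span $E^h$ and $M_\sigma\rho(\gamma)v=\rho(\sigma\gamma\sigma^{-1})v$. We have thus extended $\rho$ to $\pi_1(U)$, and this defines $\calH$.

The sheaves $\iota^*\calH$, $\calH^c$ and $\calH^\vee$ all satisfy $(*)_{P^*}$. They are therefore geometrically isomorphic and absolutely irreducible, so any two of them differ by a character of $\Gal_\QQ$. Since $D$ surjects onto $\Gal_\QQ$, this character can be read off from the action of $D$ on the line $\im(\gamma_1-1)$ in each sheaf. Note that $\iota$ fixes the point $z=1$. Note also that the line in $\calH^\vee$ is dual to $E^h/\ker(r-I)$.

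Suppose that $h$ is odd. Then $D$ acts on $L$ by a character of order $2$, and $E^h=L\oplus\ker(r-I)$ as a $D$-module. So $D$ acts by this same character on the lines in $\calH^\vee$ and $\calH^c$. It acts by some character of order $2$ on the line in $\iota^*\calH$. This proves (\ref{P:hyper odd}).

Suppose that $h$ is even. Then $D$ acts trivially on $L$, and hence on the lines in $\iota^*\calH$ and $\calH^c$. Put $N=r-I$. From $M_\sigma N=\chi(\sigma)NM_\sigma$, we see that $D$ acts on $E^h/\ker N$ by $\chi^{-1}$. So it acts by $\chi$ on the line in $\calH^\vee$, and trivially on the line in $\calH^\vee(-1)$. This proves (\ref{P:hyper even}). \qed

\section{Families of quadratic twists}\label{S:twists}

\subsection{Setup}

Throughout this section, $n\geq 4$ is even and $\varphi(d)<4\lfloor n/4\rfloor$. Put $h=2\lfloor n/4\rfloor$; it is even and greater than $e$. Choose $P$ and integers $m$ and $a$ as follows.
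\begin{center}
\begin{tabular}{c|l|c|c|c}
Case & & $P$ & $m$ & $a$\\ \hline
1 & $n\equiv 0\pmod 4$ & $(x-1)^{h-e}\Phi$ & $1$ & $1$\\
2 & $n\equiv 2\pmod 4$, \ $d\neq4$ & $(x-1)^{h-e}\Phi$ & $2$ & $0$\\
3 & $n\equiv 2\pmod 4$, \ $d=4$ & $(x-1)^{h}$ & $4$ & $0$
\end{tabular}
\end{center}
In every case $n=2h+2-2a$. Let $A$ and $\calH$ be the matrix and the sheaf attached to $P$ in \S\ref{S:hyper}.

The field $K$ contains the $m$-th roots of unity, and they form the kernel of $[m]$ in $T(\QQ)$. So $[m]\colon T\to T$ is a Galois cover over $\QQ$. It defines a character $\theta\colon\pi_1(T)\to K^\times\subseteq E^\times$ of order $m$, and $\iota^*\theta=\theta^c=\theta^{-1}$. Its local monodromy $\theta_0$ at $0$ is a primitive $m$-th root of unity. Define
\[
\calF=[2]^*\calH\otimes\kappa(\Tr z)\otimes\theta.
\]
At the two points with $z^2=-1$, the first two factors both have local monodromy $-1$. Hence $\calF$ extends to a sheaf on $U$.

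\begin{lemma}\label{L:F}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item \label{L:F dual} We have $\iota^*\calF\cong\calF^\vee(-1)$ and $\calF^c\cong\calF^\vee(-1)$.
\item \label{L:F local} The local monodromy of $\calF$ at $\pm1$ is a transvection. At $0$ and $\infty$ it is conjugate to $C$ and $C^{-1}$, where $C=-\theta_0A^2$, and $\dim\ker(C+I)=a$. All of this also holds modulo $\lambda$.
\item \label{L:F irr} The representation $\overline\calF$ is irreducible and is not isomorphic to its dual.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (\ref{L:F dual}) follows from Proposition~\ref{P:hyper}(\ref{P:hyper even}), since $\iota$ commutes with $[2]$ and fixes $\Tr z$.

The local monodromy in (\ref{L:F local}) is read off from (\ref{E:rho}), using that $\Tr z$ has simple poles at $0$ and $\infty$. The matrix $A$ is cyclic over $E$ and over $k$. So over either field, $\dim\ker(C+I)$ is the number of roots of the separable polynomial $\theta_0x^2-1$ that are roots of $P$. In Case 1 the only such root is $1$. There is none in Cases 2 and 3.

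For (\ref{L:F irr}), let $\delta$ be the quadratic character of the cover $[2]$; it has local monodromy $-1$ at $0$. If $[2]^*\overline\calH$ were reducible, then $\overline\calH\cong\overline\calH\otimes\delta$. So $A$ would be conjugate to $-A$ over $k$, contrary to Lemma~\ref{L:coprime}. Thus $\overline\calF$ is irreducible.

Suppose that $\overline\calF$ is self-dual. In Case 3 this is impossible, since the only eigenvalue of $C$ is $-\theta_0$, which has order $4$. In Cases 1 and 2 we have $\theta^2=1$, so $[2]^*\overline\calH$ is self-dual. Then $\overline\calH^\vee$ is isomorphic to $\overline\calH$ or to $\overline\calH\otimes\delta$, and $A^{-1}$ is conjugate over $k$ to $A$ or to $-A$. The first fails because no root of $\Phi$ is the inverse of a root of $P$. The second fails because $1$ is an eigenvalue of $A^{-1}$ but not of $-A$.
\end{proof}

\subsection{Main representation}

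Define the surface
\[
M=\bigl\{(\tau,w)\in T\times\Aff^1 : (w^2-4)\bigl(w^2-(\Tr\tau)^2\bigr)\neq 0\bigr\}
\]
over $\QQ$. It has the involution $(\tau,w)\mapsto(\tau^{-1},w)$, which we again call $\iota$. On $T\times M$, consider the function
\[
f(z,\tau,w)=\Tr(z/\tau)-w.
\]
For each $(\tau,w)\in M$, it has two distinct zeros in $z$, and neither is $\pm1$. Let $Y\subseteq U\times M$ be the open subset where $f\neq0$. The complement of $Y$ in $\overline T\times M$ is then finite \'etale over $M$. Let $j\colon Y\to\overline T\times M$ be the inclusion and $\pi\colon \overline T\times M\to M$ the projection. Define
\[
\calV=R^1\pi_*\,j_*\bigl(\calF\otimes\kappa(f)\bigr)(1).
\]
Since we are in characteristic $0$, this sheaf is lisse and its formation commutes with base change; see \cite{Katz} or \cite[\S3]{DW}. For $\tau\in T(\QQ)$ with $\tau^4\neq 1$, let $\calV_\tau$ be the restriction of $\calV$ to the $w$-line over $\tau$. It is a sheaf on $\Aff^1_\QQ$ minus the four distinct points $\pm2$ and $\pm\Tr\tau$.

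\begin{proposition}\label{P:V}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item \label{P:V dual} We have $\iota^*\calV\cong\calV^\vee$ and $\calV^c\cong\calV^\vee$.
\item \label{P:V local} The sheaf $\calV$ has rank $n$. The local monodromy of $\calV_\tau$ at $\pm\Tr\tau$ is a reflection. At $\pm2$ it is a matrix $u$ with $(u-I)^2=0$.
\end{enumerate}
\end{proposition}

\subsection{Big monodromy}

The next proposition collects what we need to show, in \S\ref{S:criterion}, that $\Gamma(\calV_\tau)$ contains $G(\FF_p)$.

\begin{proposition}\label{P:mono}
The group $\Gamma(\calV_\tau)$ is irreducible and primitive. It contains a reflection and an element $u\neq I$ with $(u-I)^2=0$. There is no character $\eta$ such that $\overline{\calV_\tau}^{\,\vee}\cong\overline{\calV_\tau}\otimes\eta$.
\end{proposition}

\subsection{Middle convolution}\label{SS:MC}

Let $F$ be a field of characteristic not $2$. Let $W$ be a representation of a free group over $F$, given by matrices $A_1,\dots,A_l$. Its middle convolution $\MC(W)=\MC_{-1}(W)$, as defined in \cite[\S2.1]{DR2}, is the quotient
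\[
\MC(W)=W^l/(\mathcal K_1\oplus\dots\oplus\mathcal K_l\oplus\mathcal L).
\]
The generators act on $W^l$ by block matrices $B_1,\dots,B_l$ whose blocks are universal linear expressions in the $A_i$. We have $\mathcal K_i\cong\ker(A_i-I)$; on it, $B_i$ acts as $-1$ and the other $B_j$ act trivially. We have $\mathcal L\cong\ker(A_1\cdots A_l+I)$, with trivial action.

Assume that $W$ is absolutely irreducible of dimension greater than $1$. Then the following hold; see \cite[Theorems 1.1 and 2.4]{DR2} and \cite[\S3 and Lemma 4.1]{DR1}.
\begin{enumerate}[(M1)]
\item We have $\dim\MC(W)=\sum_i\rank(A_i-I)-\dim\ker(A_1\cdots A_l+I)$.
\item The representation $\MC(W)$ is absolutely irreducible, and $\MC(\MC(W))\cong W$.
\item The action of $B_i$ on the image of $B_i-I$ in $\MC(W)$ is isomorphic to the action of $-A_i$ on $\im(A_i-I)$.
\item Suppose that $F=\CC$ and that $W$ is the monodromy of a local system $\calW$ on the $s$-line minus $l$ points. Then $\MC(W)$ is the monodromy of the local system on the $w$-line with fibers $H^1\bigl(\PP^1,j_*(\calW\otimes\kappa(s-w))\bigr)$.
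\end{enumerate}
We may use (M4) with $F=E$, by choosing a field embedding $E\hookrightarrow\CC$. Together with Poincar\'e duality, it gives $\MC(W^\vee)\cong\MC(W)^\vee$ over $E$.

We also need to reduce modulo $\lambda$. Suppose that the $A_i$ have entries in $\OO$ and that the reduction $\overline W$ is irreducible over $k$. Suppose also that reduction does not change the dimensions of the spaces $\ker(A_i-I)$ and $\ker(A_1\cdots A_l+I)$. Then $W^l$, $\mathcal K_i$ and $\mathcal L$ reduce, up to semisimplification, to the corresponding representations for $\overline W$. Hence
\begin{equation}\label{E:reduction}
\overline{\MC(W)}\cong\MC(\overline W).
\end{equation}

\subsection{Proof of Proposition~\ref{P:V}}\label{SS:proof V}

Poincar\'e duality \cite[V.2.2]{Milne} gives
\[
\calV^\vee\cong R^1\pi_*\,j_*\bigl(\calF^\vee\otimes\kappa(f)\bigr).
\]
By Lemma~\ref{L:F}(\ref{L:F dual}), we can replace $\calF^\vee$ here by $\calF^c(1)$ or by $(\iota^*\calF)(1)$. The first choice gives $\calV^c$. The second gives $\iota^*\calV$, because $f$ is invariant under $(z,\tau,w)\mapsto(z^{-1},\tau^{-1},w)$. This proves (\ref{P:V dual}).

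For (\ref{P:V local}), we work over $\CC$. Consider the double cover
\[
s\colon \overline T\to\PP^1,\qquad s(z)=\Tr(z/\tau).
\]
Its involution is $\iota_\tau\colon z\mapsto\tau^2/z$. It is ramified exactly at $z=\pm\tau$, which lie over $\pm2$. The fiber over $\pm\Tr\tau$ is $\{\pm1,\pm\tau^2\}$, with matching signs, and the fiber over $\infty$ is $\{0,\infty\}$. Since $\tau^4\neq1$, the points $\pm\tau$ and $\pm\tau^2$ lie in $U$.

Let $\calW=s_*\calF$. It is a local system of rank $2h$ on $\Aff^1-\{\pm2,\pm\Tr\tau\}$. By Lemma~\ref{L:F}(\ref{L:F local}), its local monodromy is as follows, both over $E$ and modulo $\lambda$:
\begin{itemize}
\item at $\pm\Tr\tau$, a transvection;
\item at $\pm2$, an involution whose $(-1)$-eigenspace has dimension $h$;
\item at $\infty$, a matrix conjugate to $C\oplus C^{-1}$.
\end{itemize}
We have $s^*\overline\calW\cong\overline\calF\oplus\iota_\tau^*\overline\calF$. The two summands are irreducible. They are not isomorphic, since only the first is ramified at $z=1$. So $\overline\calW$ is irreducible, and $\calW$ is absolutely irreducible.

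Since $f=s(z)-w$ and $s$ is finite, the projection formula and (M4) identify $\calV_\tau$ geometrically with $\MC(\calW)$. By (M1), its rank is
\[
1+1+h+h-2a=n.
\]
By (M3), the transvections of $\calW$ give reflections, and the involutions give matrices $u$ that act trivially on $\im(u-I)$. \qed

\subsection{Proof of Proposition~\ref{P:mono}}

Put $V=\overline{\calV_\tau}$ and $\Gamma=\Gamma(\calV_\tau)$. By the local description in \S\ref{SS:proof V}, the isomorphism (\ref{E:reduction}) applies to $\calW$ and to $\calW^\vee$. Therefore
\[
V\cong\MC(\overline\calW)\qquad\text{and}\qquad V^\vee\cong\MC(\overline\calW^\vee).
\]
In particular, $V$ is irreducible by (M2). By Proposition~\ref{P:V}(\ref{P:V local}), the group $\Gamma$ is generated by two reflections and two elements $u_1,u_2$ with $(u_i-I)^2=0$. Two reflections have a common non-zero fixed vector, since $n\geq4$. So some $u_i$ is non-trivial.

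Suppose that $\Gamma$ transitively permutes the summands of a decomposition $V=V_1\oplus\dots\oplus V_b$ with $b\geq2$. We have $u_i^p=I$. If $u_i$ moved a summand, it would have an orbit of length $p$, and then $(u_i-I)^{p-1}\neq0$. So $u_1$ and $u_2$ stabilize every summand. Since one of them is a non-trivial unipotent matrix, the summands have dimension at least $2$. An element $g$ that moves a summand then has $\rank(g-I)\geq 2$, so the reflections also stabilize every summand. This contradicts transitivity, so $\Gamma$ is primitive.

Finally, suppose that $V^\vee\cong V\otimes\eta$. Comparing eigenvalues shows that $\eta$ is trivial on the $u_i$ and, since $n\geq 3$, on the reflections. So $V^\vee\cong V$, and (M2) gives $\overline\calW^\vee\cong\overline\calW$. Pulling back by $s$, we find that $\overline\calF^\vee$ is isomorphic to $\overline\calF$ or to $\iota_\tau^*\overline\calF$. The first is excluded by Lemma~\ref{L:F}(\ref{L:F irr}). The second is excluded because $\overline\calF^\vee$ is ramified at $z=1$. \qed

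\section{A criterion}\label{S:criterion}

\subsection{Statement}

Let $\calV$ be any sheaf of rank $n\geq3$ on a dense open subset $X$ of $\PP^1_\QQ$ such that $\calV^c\cong\calV^\vee$. Put $V=\overline\calV$ and $\Gamma=\Gamma(\calV)\subseteq\GL_n(k)$. Consider the following conditions.
\begin{enumerate}[(A)]
\item \label{A} The group $\Gamma$ is irreducible and primitive, and it contains a reflection.
\item \label{B} There is no character $\eta$ with $V^\vee\cong V\otimes\eta$.
\item \label{C} If $n=4$ or $n=6$, then $\Gamma$ contains an element $u\neq I$ with $(u-I)^2=0$. If $n=3$, then $p$ divides $|\Gamma|$. If $n=5$ or $(n,p)=(3,5)$, then the image of $\Gamma$ in $\PGL_n(k)$ has an element of order greater than $12$.
\item \label{D} There are a morphism $\phi\colon\PP^1_\QQ\to\PP^1_\QQ$ that is geometrically a cyclic cover, and a character $\psi$ of $\pi_1(\phi^{-1}(X))$ with $\psi^c=\psi^{-1}$, such that $\phi^*\calV\otimes\psi$ has trivial determinant.
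\end{enumerate}

\begin{theorem}\label{T:criterion}
If \textup{(\ref{A})--(\ref{D})} hold, then $G(\ZZ_p)$ is regular over $\QQ$.
\end{theorem}

\subsection{Reflection groups}

We use the classification of Zalesski\u\i--Sere\v zkin \cite{ZS} and Wagner \cite{Wag}, which is summarized in \cite[\S1]{KM}. In the statement below, all the groups on their list that preserve a symmetric form are collected in one case. These are the finite orthogonal groups, the symmetric groups and the reductions of Coxeter groups.

\begin{theorem}[Zalesski\u\i--Sere\v zkin, Wagner]\label{T:ZSW}
Let $p\geq5$ and $n\geq 3$. Let $R\subseteq\GL_n(k)$ be a finite irreducible group generated by reflections. Up to conjugacy, one of the following holds.
\begin{enumerate}[\upshape(a)]
\item \label{ZS a} The group $R$ contains $\SL_n(\FF_q)$ or $\SU_n(\FF_q)$ for some power $q$ of $p$.
\item \label{ZS b} The group $R$ preserves a non-degenerate symmetric bilinear form.
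\item \label{ZS c} The group $R$ is monomial. Its diagonal subgroup $R_0$ is not scalar, and $R/R_0\cong\mathfrak S_n$.
\item \label{ZS d} The group $R$ is the reduction of one of the complex reflection groups $G_{24}$, $G_{27}$ \textup{(}$n=3$\textup{)}, $G_{29}$, $G_{31}$ \textup{(}$n=4$\textup{)}, $G_{33}$ \textup{(}$n=5$\textup{)} or $G_{34}$ \textup{(}$n=6$\textup{)}; or $(n,p)=(3,5)$ and $R\cong 2\times 3.\mathfrak A_7$.
\end{enumerate}
\end{theorem}

We recall the structure of the groups in (\ref{ZS d}) from \cite{LT} and \cite{Atlas}. We have
\[
G_{24}\cong2\times\PSL_2(\FF_7),\quad G_{27}\cong2\times3.\mathfrak A_6,\quad G_{33}\cong2\times\PSp_4(\FF_3),\quad G_{34}\cong 6.\PSU_4(\FF_3).2.
\]
The group $G_{34}$ is defined over $\QQ(\sqrt{-3})$. In $G_{29}$ and $G_{31}$, the largest normal $2$-subgroup is $4\circ2^{1+4}$, and it is irreducible.

\begin{lemma}\label{L:big}
Let $\Gamma$ be a subgroup of $\GL_n(\FF_p)$ if $p$ splits, and of $\Un_n(\FF_p)$ if $p$ is inert. If $\Gamma$ satisfies \textup{(\ref{A})}, \textup{(\ref{B})} and \textup{(\ref{C})}, then $\Gamma\supseteq G(\FF_p)$.
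\end{lemma}

\begin{proof}
Let $R$ be the normal subgroup of $\Gamma$ generated by its reflections. By primitivity and Clifford's theorem, $V$ is isotypic under every normal subgroup of $\Gamma$. A reflection has $-1$ as a simple eigenvalue, so $R$ is irreducible. We go through the cases of Theorem~\ref{T:ZSW}.

In case (\ref{ZS b}), the form is unique up to a scalar. So $\Gamma$ preserves it up to a character, contrary to (\ref{B}).

In case (\ref{ZS c}) with $n\geq5$, the group $R_0$ is the largest solvable normal subgroup of $R$. It is thus an abelian normal subgroup of $\Gamma$ that is not scalar, contrary to primitivity.

Next we claim that if $n\in\{3,4,6\}$, then $\Gamma$ has no irreducible normal subgroup $Q$ of order prime to $p$. By (\ref{C}), there is a $u\in\Gamma$ of order $p$ whose minimal polynomial has degree at most $3$. Given such a $Q$, the group $Q\langle u\rangle$ would be $p$-solvable and irreducible, so it would have no non-trivial normal $p$-subgroup. By Hall and Higman \cite[Theorem B]{HH}, the minimal polynomial of $u$ would then have degree at least $p-1\geq4$. This proves the claim. The claim excludes case (\ref{ZS c}) with $n\leq4$, and it excludes $G_{29}$ and $G_{31}$. When $n=3$, it also shows that $p$ divides $|R|$.

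So $G_{24}$ can occur only for $p=7$. In that case its representation is the symmetric square of the natural representation of $\SL_2(\FF_7)$, up to signs, and we are back in case (\ref{ZS b}).

Suppose that $R$ is $G_{27}$, $2\times 3.\mathfrak A_7$ or $G_{33}$. Then $n=5$ or $(n,p)=(3,5)$. The derived group $R'$ is irreducible and quasi-simple. Its simple quotient $S$ is $\mathfrak A_6$, $\mathfrak A_7$ or $\PSp_4(\FF_3)$. An element of $\Gamma$ that acts trivially on $S$ centralizes the perfect group $R'$, and so is a scalar. Hence the image of $\Gamma$ in $\PGL_n(k)$ embeds in $\Aut(S)$. None of these three automorphism groups has an element of order greater than $12$ \cite{Atlas}. This contradicts (\ref{C}).

Suppose that $R$ is $G_{34}$, and take $u$ as in (\ref{C}). The group $R'$ is quasi-simple. It is irreducible, since it is isotypic and has index $2$ in $R$. The outer automorphism group of $\PSU_4(\FF_3)$ has order $8$. So, arguing as above, $u$ is a scalar multiple of an element $g\in R'$. Then $u$ is the $p$-part of $g$, and $u\in R$. Now $V$ is obtained by reducing an $R$-lattice $\Lambda$ over an unramified extension $\OO'$ of $\ZZ_p$. The module $\Lambda/\Lambda^u$ is non-zero and torsion-free over the discrete valuation ring $\OO'[\zeta_p]$, with $u$ acting as $\zeta_p$. It is therefore free. So $(u-I)^{p-2}$ is non-zero on its reduction modulo $p$, which is a quotient of $\Lambda/p\Lambda$. This contradicts $(u-I)^2=0$.

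We are left with case (\ref{ZS a}). Thus $\Gamma$ contains a conjugate $N$ of $\SL_n(\FF_q)$ or $\SU_n(\FF_q)$. Since $N$ is perfect, $N\subseteq G(\FF_p)$. The traces of the elements of $N$ generate $\FF_q$ or $\FF_{q^2}$, respectively. In the split case, this forces $N\cong\SL_n(\FF_p)$. In the inert case, all traces lie in $\FF_{p^2}$ and satisfy $\tr(g)^p=\tr(g^{-1})$. For $n\geq3$ this identity fails on $\SL_n(\FF_p)$, so $N\cong\SU_n(\FF_p)$. In both cases, comparing orders gives $N=G(\FF_p)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:criterion}}

Since $V$ is irreducible, the representation $\calV$ has a unique stable lattice $\Lambda$ up to scaling.

Suppose that $p$ is inert. The isomorphism $\calV^c\cong\calV^\vee$ gives a non-degenerate $\pi_1(X)$-invariant sesquilinear form, which is unique up to a scalar. By Hilbert's Theorem 90, we can scale it to be Hermitian. The dual lattice of $\Lambda$ is stable, so it is $p^i\Lambda$ for some $i$. After multiplying the form by a power of $p$, we may therefore assume that it is unimodular on $\Lambda$.

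So in suitable coordinates, $\pi_1(X)$ acts through $\GL_n(\ZZ_p)$ in the split case and through $\Un_n(\ZZ_p)$ in the inert case. By Lemma~\ref{L:big}, we have $\Gamma\supseteq G(\FF_p)$.

Shrink $X$ so that $\phi$ is \'etale over it, and put $X'=\phi^{-1}(X)$. By (\ref{D}), the sheaf $\phi^*\calV\otimes\psi$ gives a homomorphism
\[
\beta\colon\pi_1(X')\to G(\ZZ_p).
\]
As $\phi$ is geometrically cyclic, the second derived subgroup of $\pi_1(X_{\Qbar})$ lies in the derived subgroup of $\pi_1(X'_{\Qbar})$. The character $\psi$ is trivial on the latter. Since $G(\FF_p)$ is perfect, it follows that $\beta(\pi_1(X'_{\Qbar}))$ surjects onto $G(\FF_p)$.

For $p\geq5$, the group $G(\ZZ_p)$ has no proper closed subgroup that surjects onto $G(\FF_p)$. This holds for every simply connected semisimple group over $\ZZ_p$ \cite[Theorem 1.3]{Vas}. Therefore
\[
\beta(\pi_1(X'_{\Qbar}))=\beta(\pi_1(X'))=G(\ZZ_p).
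\]
The function field of $X'$ is $\QQ(t)$, so the kernel of $\beta$ cuts out the desired regular extension. \qed

\section{Proof of Theorem~\ref{T:main} for odd $n$}\label{S:odd}

Let $n\geq3$ be odd with $\varphi(d)<2n$, that is, with $n>e$. The prime $5$ is inert in both $\QQ(\sqrt{-2})$ and $\QQ(\sqrt{-3})$. So the case $(n,d,p)=(3,8,5)$ follows from the case $(3,3,5)$, and we exclude it.

Take $h=n$ and $P=(x-1)^{n-e}\Phi$. Let $\calH$ be the sheaf of Proposition~\ref{P:hyper}; it satisfies $\calH^c\cong\calH^\vee$. We verify the conditions of \S\ref{S:criterion} for $\calH$. The group $\Gamma=\Gamma(\calH)$ is generated by the reductions of $A$, $B$ and $-I$. By \S\ref{SS:matrices}, it is irreducible and contains the reflection $r=A^{-1}B$.

\subsection{Condition (\ref{A})}

Suppose that $\Gamma$ transitively permutes $b\geq2$ summands of a direct sum decomposition of $k^n$. We claim that $A$ or $B$ permutes them in a single $b$-cycle. If $r$ stabilizes every summand, then $A$ and $B$ induce the same permutation, and the claim is clear. Otherwise the summands are lines and $r$ induces a transposition $(i\,j)$. If $i$ and $j$ lie in the same cycle of $A$, then $A$ is a $b$-cycle by transitivity. If they do not, then $A$ has exactly two cycles, and $B=Ar$ is a $b$-cycle.

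It follows that $P$ modulo $\lambda$ is a polynomial in $x^b$. Take a prime $\ell\mid b$. We have $\ell\neq p$, since the roots of $\Phi$ are simple roots of $P$. Since $P(1)=0$, every $\ell$-th root of unity in $k$ is a root of $P$. So a primitive $\ell$-th root of unity and its inverse are both roots of $\Phi$, which is impossible. Hence $\Gamma$ is primitive.

\subsection{Condition (\ref{B})}

Suppose that $\overline\calH^\vee\cong\overline\calH\otimes\eta$, and put $\xi=\eta(\gamma_0)$. The multiset $\Sigma$ of roots of $P$ in $k$ then satisfies $\Sigma^{-1}=\xi\Sigma$. Since $1\in\Sigma$, the element $\xi$ is either $1$ or a primitive $d$-th root of unity. So the equality lifts to complex $d$-th roots of unity, and we keep the same letters for the lifts.

The sum $y\in K$ of the complex roots of $P$ therefore satisfies $\bar y=\xi y$. The difference $y-\bar y$ is the Gauss sum of $\chi_K$, which is non-zero. So $\xi\neq1$ and $\xi\in K$. This forces $d=3$ or $d=4$. But then $e=1$, so $1$ is the only repeated root of $P$. The equality $\Sigma^{-1}=\xi\Sigma$ then gives $\xi=1$, a contradiction.

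\subsection{Condition (\ref{C})}

The order of $A$ in $\PGL_n(k)$ is divisible by $d$. If $n-e\geq2$, then the cyclic matrix $A$ is not semisimple, and this order is divisible by $dp\geq15$. In that case (\ref{C}) holds.

Now suppose that $n-e=1$. If $n=5$, then $\varphi(d)=8$ and $d\geq15$, so (\ref{C}) holds. If $n=3$, then $d=8$ and $p\geq7$, and we must show that $p$ divides $|\Gamma|$.

If it does not, then the representation of $\Gamma$ lifts to an irreducible complex representation with the same Brauer character. In this lift, $A^{-1}B$ is a reflection. The eigenvalues of $A$ are $1$, $\exp(\pi i/4)$ and $\exp(3\pi i/4)$, or their complex conjugates. The eigenvalues of $B$ are their negatives. A finite group preserves a definite Hermitian form. So by \cite[Corollary 4.7]{BH}, the two sets of eigenvalues interlace on the unit circle. This is false, since they lie in opposite open half-planes.

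\subsection{Condition (\ref{D})}

Put $\varepsilon=\det\calH$. Its local monodromy at $\pm1$ is $-1$, so $\varepsilon^2$ is a character of $\pi_1(T)$. By Proposition~\ref{P:hyper}(\ref{P:hyper odd}), we have $\iota^*\varepsilon^2=\varepsilon^{-2}$.

Take $\phi=[12]$, as a map from $\overline T\cong\PP^1_\QQ$ to itself. By Lemma~\ref{L:torus}, we have $(\phi^*\varepsilon)^4=1$. Put $\psi=(\phi^*\varepsilon)^{-n}$. Then $\psi^c=\psi^{-1}$, and
\[
\det(\phi^*\calH\otimes\psi)=(\phi^*\varepsilon)^{1-n^2}=1,
\]
because $n^2\equiv1\pmod4$.

By Theorem~\ref{T:criterion}, the group $G(\ZZ_p)$ is regular over $\QQ$, and hence so are its quotients. \qed

\section{Proof of Theorem~\ref{T:main} for even $n$}\label{S:even}

Let $n\geq4$ be even with $\varphi(d)<4\lfloor n/4\rfloor$, and let $\calV$ be the sheaf on $M$ from \S\ref{S:twists}. Choose $\tau_0\in T(\QQ)$ of infinite order, and put
\[
\tau_1=\tau_0^{12}\qquad\text{and}\qquad b=\Tr\tau_1\in\QQ^\times.
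\]
By Propositions~\ref{P:V} and \ref{P:mono}, the sheaf $\calV_{\tau_1}$ satisfies $\calV_{\tau_1}^c\cong\calV_{\tau_1}^\vee$ and conditions (\ref{A}), (\ref{B}) and (\ref{C}). It remains to check (\ref{D}).

\begin{lemma}\label{L:det}
There is an $\alpha\in\QQ^\times$ such that $\det\calV_{\tau_1}=\kappa\bigl(\alpha(w^2-b^2)\bigr)$.
\end{lemma}

\begin{proof}
Consider the character
\[
\varepsilon=\det\calV\otimes\kappa\bigl(w^2-(\Tr\tau)^2\bigr)
\]
of $\pi_1(M)$. The complement of $M$ in $T\times\Aff^1$ consists of the four geometrically irreducible curves $w=\pm2$ and $w=\pm\Tr\tau$. The line $\tau=\tau_1$ meets each of them transversally, at a point that lies on none of the others. So by Proposition~\ref{P:V}(\ref{P:V local}), the local monodromy of $\det\calV$ is $1$ along $w=\pm2$ and $-1$ along $w=\pm\Tr\tau$. Hence $\varepsilon$ is unramified along all four curves. By purity, it is a character of $\pi_1(T\times\Aff^1)$, and this group equals $\pi_1(T)$ because we are in characteristic $0$.

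The function $w^2-(\Tr\tau)^2$ is invariant under $\iota$. So Proposition~\ref{P:V}(\ref{P:V dual}) gives $\iota^*\varepsilon=\varepsilon^{-1}$. By Lemma~\ref{L:torus}, we have $[12]^*\varepsilon=\kappa(\alpha)$ for some $\alpha\in\QQ^\times$. Since $\tau_1=[12](\tau_0)$, the restriction of $\varepsilon$ to the line $\tau=\tau_1$ is $\kappa(\alpha)$.
\end{proof}

Define the degree $2$ map $\phi\colon\PP^1_\QQ\to\PP^1_\QQ$ by
\[
\phi(t)=b\,\frac{\alpha+t^2}{\alpha-t^2}.
\]
We have
\[
\alpha\bigl(\phi(t)^2-b^2\bigr)=\Bigl(\frac{2\alpha bt}{\alpha-t^2}\Bigr)^2.
\]
So $\phi^*\calV_{\tau_1}$ has trivial determinant by Lemma~\ref{L:det}, and (\ref{D}) holds with $\psi=1$. By Theorem~\ref{T:criterion}, the group $G(\ZZ_p)$ and its quotients are regular over $\QQ$. This completes the proof of Theorem~\ref{T:main}. \qed

\begin{thebibliography}{Zyw14}

\bibitem[Atlas]{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

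\bibitem[BH89]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

\bibitem[Det08]{Det} M.~Dettweiler, \emph{On the middle convolution of local systems}, with an appendix by M.~Dettweiler and S.~Reiter, arXiv:0810.3334.

\bibitem[DR00]{DR1} M.~Dettweiler and S.~Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. \textbf{30} (2000), 761--798.

\bibitem[DR03]{DR2} M.~Dettweiler and S.~Reiter, \emph{On the middle convolution}, arXiv:math/0305311; published as \emph{Middle convolution of Fuchsian systems and the construction of rigid differential systems}, J. Algebra \textbf{318} (2007), 1--24. Numbering refers to the arXiv version.

\bibitem[DR23]{DR3} M.~Dettweiler and S.~Reiter, \emph{On Galois realizations of special linear groups}, arXiv:2309.14115.

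\bibitem[DW06]{DW} M.~Dettweiler and S.~Wewers, \emph{Variation of local systems and parabolic cohomology}, Israel J. Math. \textbf{156} (2006), 157--185.

\bibitem[GLY16]{GLY} R.~Guralnick, F.~L\"ubeck and J.~Yu, \emph{Rational rigidity for $F_4(p)$}, Adv. Math. \textbf{302} (2016), 48--58.

\bibitem[Hal08]{Hall} C.~Hall, \emph{Big symplectic or orthogonal monodromy modulo $\ell$}, Duke Math. J. \textbf{141} (2008), 179--203.

\bibitem[HH56]{HH} P.~Hall and G.~Higman, \emph{On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem}, Proc. London Math. Soc. (3) \textbf{6} (1956), 1--42.

\bibitem[H$^+$26]{M23} X.~Huang, B.~Jackson, K.-H. Lee, B.~Poonen, R.~Pries and S.~Zhang, \emph{The Mathieu group $M_{23}$ is a Galois group over $\QQ$}, arXiv:2608.08538.

\bibitem[Kar26]{Kar} E.~E. Karabiyik, \emph{The groups $\SL_2(\FF_{13})$ and $\SL_2(\FF_{19})$ are Galois over $\QQ$}, arXiv:2609.03946.

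\bibitem[Kat96]{Katz} N.~M. Katz, \emph{Rigid local systems}, Annals of Mathematics Studies 139, Princeton University Press, 1996.

\bibitem[KM97]{KM} G.~Kemper and G.~Malle, \emph{The finite irreducible linear groups with polynomial ring of invariants}, Transform. Groups \textbf{2} (1997), 57--89.

\bibitem[LT09]{LT} G.~I. Lehrer and D.~E. Taylor, \emph{Unitary reflection groups}, Cambridge University Press, 2009.

\bibitem[Mal90]{Mal} G.~Malle, \emph{Some unitary groups as Galois groups over $\QQ$}, J. Algebra \textbf{131} (1990), 476--482.

\bibitem[MM18]{MM} G.~Malle and B.~H. Matzat, \emph{Inverse Galois theory}, second edition, Springer, 2018.

\bibitem[Mil80]{Milne} J.~S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[Nes26]{Nes} S.~Nesterov, \emph{Simple Lie groups of type $A_n$ as Galois groups over $\QQ$}, arXiv:2604.27402.

\bibitem[Tho85]{Tho} J.~G. Thompson, \emph{$\PSL_3$ and Galois groups over $\QQ$}, Proceedings of the Rutgers group theory year 1983--1984, Cambridge University Press, 1985, 309--319.

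\bibitem[Vas02]{Vas} A.~Vasiu, \emph{Surjectivity criteria for $p$-adic representations, Part I}, arXiv:math/0209237.

\bibitem[Wag81]{Wag} A.~Wagner, \emph{Determination of the finite primitive reflection groups over an arbitrary field of characteristic not two, I--III}, Geom. Dedicata \textbf{9} (1980), 239--253; \textbf{10} (1981), 191--203 and 475--523.

\bibitem[ZS80]{ZS} A.~E. Zalesski\u\i\ and V.~N. Sere\v zkin, \emph{Finite linear groups generated by reflections}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 1279--1307.

\bibitem[Zyw14]{ZywO} D.~Zywina, \emph{The inverse Galois problem for orthogonal groups}, arXiv:1409.1151.

\bibitem[Zyw15]{ZywPSL2} D.~Zywina, \emph{The inverse Galois problem for $\PSL_2(\FF_p)$}, Duke Math. J. \textbf{164} (2015), 2253--2292.

\end{thebibliography}

\end{document}
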